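\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\op{{\rm op}_\eps}
\def\WP{{\rm WP}}
\def\Cc{{\mathcal C}_0^\infty}
\def\G{{\mathcal G}}
\def\En{{\mathcal E}}
\numberwithin{equation}{section}

\begin{document}

\title[Wigner measure propagation and Sobolev potentials]{Wigner measure propagation and Sobolev potentials: the sharp threshold for pure states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spaces $W^{\sigma,p}(\R^d)$, $\sigma\geq2$, $1<p<\infty$, whose potentials admit a classical limit for individual pure states. If $\sigma>1+\frac{d-1}{p}$, every Wigner probability measure which avoids a fixed null set follows the DiPerna--Lions flow. At and below this exponent the statement fails, even for a ${\mathcal C}^1$ potential and a smooth initial measure. Hence the average over initial data in the theorem of Ambrosio, Figalli, Friesecke, Giannoulis and Paul cannot be removed when $d\geq3$.
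\end{abstract}
\maketitle

\section{Introduction}

This article is about the limit $\eps\to0$ in the Schr\"odinger equation
\begin{equation}\label{eq:S}
i\eps\partial_t\psi^\eps=H^\eps\psi^\eps,\qquad H^\eps=-\frac{\eps^2}{2}\Delta+V(x),\qquad \psi^\eps(0)=\psi^\eps_0\in L^2(\R^d),
\end{equation}
for potentials of Sobolev regularity. Throughout, $d\geq 2$, the data have norm one, and $V\in L^2_{loc}(\R^d)$ is real and bounded from below, which makes $H^\eps$ essentially self-adjoint~\cite{Ka}. The limit is described by the Wigner transforms
$$W^\eps(\psi)(x,\xi)=(2\pi)^{-d}\int_{\R^d}{\rm e}^{i\xi\cdot w}\,\psi\Big(x-\frac{\eps w}{2}\Big)\overline\psi\Big(x+\frac{\eps w}{2}\Big)\,dw .$$
Along a normalized family, their limit points are nonnegative measures of mass at most one, the Wigner measures \cite{Ge,LP,Zw}. We say that a family \emph{has the Wigner measure} $\mu$ if $\mu$ is the only limit point. We write $z=(x,\xi)$. The Husimi functions $\widetilde W^\eps(\psi)=W^\eps(\psi)*(\pi\eps)^{-d}{\rm e}^{-|z|^2/\eps}$ are probability densities with the same limit points. One expects Wigner measures to be carried by the flow $\Phi^t$ of
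\begin{equation}\label{eq:N}
\dot x_t=\xi_t,\qquad \dot\xi_t=F(x_t),\qquad F=-\nabla V .
\end{equation}

\medskip

For $V\in{\mathcal C}^1$, Wigner measures solve the Liouville equation, and for $V\in{\mathcal C}^{1,1}$ they follow the flow \cite{Ge,LP}, with a rate given in~\cite{GP}. A measure preserving flow exists for much rougher forces, of class $W^{1,1}$ by DiPerna and Lions~\cite{DL} or $BV$ by Ambrosio~\cite{A04}. For bounded $BV$ forces, Ambrosio, Figalli, Friesecke, Giannoulis and Paul~\cite{AFFGP} proved convergence to this flow on average over a random family of data. Figalli, Ligab\`o and Paul~\cite{FLP} proved it for density matrices bounded by $C\eps^d$, a condition which excludes pure states. Fermanian Kammerer, G\'erard and Lasser~\cite{FGL} then asked what holds for each pure state. They obtained the propagation for conical potentials $w|g|+V_0$, along trajectories which are not tangent to $\{g=0\}$. Tangent trajectories are analyzed by Chabu~\cite{Ch}, singularities along a hypersurface by Galkowski and Wunsch~\cite{GW}, and \cite{AP,Ch} contain examples where a Dirac mass placed on an exceptional trajectory has several evolutions. These works on pure states concern singularities of a prescribed form.

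\medskip

Here we take up the same question under a regularity assumption alone: does a family of pure states follow the DiPerna--Lions flow as soon as its initial Wigner measure is absolutely continuous? For $V$ in the Bessel potential space $W^{\sigma,p}$, with $\sigma\geq2$ and $1<p<\infty$, we show that the answer is positive exactly when
$$\sigma>\sigma_p:=1+\frac{d-1}{p}.$$
This means $p>d-1$ in the scale $W^{2,p}$, and $\sigma>\frac{d+1}2$ in the scale $H^\sigma$. It is the condition under which the force has a trace on curves.

\medskip

The positive results allow a singular set. We assume
\begin{equation}\label{hyp}
\begin{gathered}
V\in W^{\sigma,p}_{loc}(\Omega),\qquad 1<p<\infty,\quad\sigma\geq2,\quad\sigma>\sigma_p,\\
\Omega=\R^d\setminus S,\qquad S\ \hbox{closed},\quad{\mathcal H}^{d-1}(S)=0 .
\end{gathered}
\end{equation}
Then $V$ is continuous on $\Omega$, but $F$ may be unbounded near every point. Since $(\sigma-1)p>d-1$, ${\mathcal H}^1$-almost every point of $\Omega$ is a Lebesgue point of $F$ \cite[Sections 5.1 and 6.2]{AH}. We define $F$ by its Lebesgue value at these points, and by $0$ elsewhere. A \emph{trajectory} is a locally absolutely continuous curve in $\Omega\times\R^d$ which satisfies~\eqref{eq:N} for almost every $t$. Our first result gives the Liouville equation on
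$$U=\Omega\times(\R^d\setminus\{0\})$$
for arbitrary data.

\begin{theorem}\label{th:liouville}
Assume \eqref{hyp}. Every sequence $\eps\to0$ has a subsequence along which, for all $t\in\R$, $W^\eps(\psi^\eps(t))$ converges in ${\mathcal D}'(U)$ to a measure $\mu_t$. The map $t\mapsto\mu_t$ is continuous, $F$ is locally integrable on $\R\times U$ for $\mu_t\,dt$, and
\begin{equation}\label{eq:L}
\partial_t\mu_t+\nabla_x\cdot(\xi\mu_t)+\nabla_\xi\cdot(F\mu_t)=0\quad\hbox{in }{\mathcal D}'(\R\times U).
\end{equation}
\end{theorem}

Nothing bounds the density of $\mu_t$, so the uniqueness theorem of \cite{DL} does not apply to~\eqref{eq:L}. We need uniqueness among all trajectories.

\begin{proposition}\label{prop:flow}
Assume \eqref{hyp}. There is a Borel set $\G\subset\R^{2d}$, with complement of Lebesgue measure zero, such that each $z\in\G$ is the origin of a trajectory $\R\ni t\mapsto\Phi^t(z)\in U$, and every trajectory issued from $z$ is a restriction of this one. The maps $\Phi^t$ are Borel.
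\end{proposition}

\begin{theorem}\label{th:prop}
Assume \eqref{hyp}, and let $(\psi_0^\eps)$ have the Wigner measure $\mu_0$. For $t\in\R$, every Wigner measure $\mu_t$ of $(\psi^\eps(t))$ satisfies $\mu_t\geq\Phi^t_*({\bf 1}_\G\,\mu_0)$. In particular, if $\mu_0(\G)=1$, then $(\psi^\eps(t))$ has the Wigner measure $\Phi^t_*\mu_0$.
\end{theorem}

\begin{remark}
The set $\G$ depends only on $V$. The theorem thus covers every family with an absolutely continuous Wigner probability measure, and every family which concentrates at a point of $\G$, whatever its profile and its scale. Assumption~\eqref{hyp} allows repulsive Coulomb interactions, and conical singularities $w|g|+V_0$ of codimension at least two with $w,V_0\in W^{\sigma,p}_{loc}$.

For $V\in W^{2,p}$ with $p>d$, the force is continuous, and the theorem can be deduced from \cite{LP} and the uniqueness argument of Caravenna and Crippa~\cite{CC} (see also~\cite{BCD}). That argument rests on a pointwise inequality for $F$. The gain of one dimension comes from estimating $F$ along curves, in the quantum as well as in the classical part of the proof.
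\end{remark}

We now turn to the critical exponent. We write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$. The next theorem describes a plate which is almost transparent for the DiPerna--Lions flow, but gathers a suitably prepared beam into a thin ray.

\begin{theorem}\label{th:counter}
Let $d\geq3$ and let $K\subset\{x_1<0,\ \xi_1>0\}$ be compact. There exist $T,R>0$ such that, for each $\delta>0$, one can find a compactly supported potential
$$V\in{\mathcal C}^1(\R^d)\cap\bigcap_{1<p<\infty}W^{\sigma_p,p}(\R^d),$$
which vanishes outside $\{0\leq x_1\leq1\}$, is smooth outside $\{x_1=0\}$, and has the following properties.
\begin{enumerate}
\item[(i)] Its DiPerna--Lions flow is $\Phi^t(x,\xi)=(x+t\xi,\xi)$ for all $t$ and all $(x,\xi)\in K$ outside a set of measure at most $\delta$.
\item[(ii)] For every probability measure $\mu_0$ on $K$, there is a family $(\psi^\eps_0)$ with Wigner measure $\mu_0$ such that $(\psi^\eps(T))$ has as its Wigner measure a probability on
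$${\mathcal T}_\delta=\{|z|\leq R,\ |x'|+|\xi'|\leq\delta\}.$$
Given any function $\omega(\eps)\to+\infty$, one can also require $\widetilde W^\eps(\psi_0^\eps)\leq\omega(\eps)$ for small $\eps$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For $d\geq2$, $\sigma\geq2$ and $1<p<\infty$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\sigma>\sigma_p$.
\item[(b)] For every compactly supported Lipschitz $V\in W^{\sigma,p}$, if $(\psi^\eps_0)$ has an absolutely continuous Wigner probability measure $\mu_0$, then $(\psi^\eps(t))$ has the Wigner measure $\Phi^t_*\mu_0$ for all $t$.
\item[(c)] For every such $V$, almost every point is the origin of a single maximal trajectory.
\end{enumerate}
\end{corollary}

The potential of Theorem~\ref{th:counter} satisfies the assumptions of \cite{AFFGP,FLP}. Therefore, for $d\geq3$, these results do not extend to all pure states with a smooth initial Wigner measure.

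Nonuniqueness of trajectories on sets of positive measure is known for general Sobolev vector fields \cite{BCD,PS,Ku} and for general Hamiltonians~\cite{GS}. Those examples are not of the form~\eqref{eq:N}. The use of thin tubes, which cost little in Sobolev norms, comes from \cite{MS,GS}, and a gathering of trajectories in successive generations appears in~\cite{Ku}. In our setting the force cannot depend on the velocity, so that each tube must guide a whole interval of energies.

\medskip

If no bound is imposed on the force, the failure is generic, and conservation of energy is essentially all that remains of classical mechanics. For $T>0$ and $V$ continuous, let ${\mathcal P}_T(V)$ be the set of curves $\gamma\in{\mathcal C}^1([0,T],\R^d)$ such that $\dot\gamma$ never vanishes and $\frac12|\dot\gamma|^2+V(\gamma)$ is constant.

\begin{theorem}\label{th:generic}
Let $d\geq3$, $1<p<\infty$, $2\leq\sigma\leq\sigma_p$ and $T>0$. Let $Y$ be the closure of the real functions of $\Cc(\R^d)$ in $W^{\sigma,p}\cap L^\infty$. Every $V$ in a dense $G_\delta$ subset of $Y$ has the following property. For each probability measure $\Pi$ on ${\mathcal P}_T(V)$, there are a sequence $\eps_n\to0$ and data $\psi_0^{\eps_n}$ such that, for all $t\in[0,T]$, the sequence $(\psi^{\eps_n}(t))$ has the Wigner measure $\int\delta_{(\gamma(t),\dot\gamma(t))}\,d\Pi(\gamma)$.
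\end{theorem}

Finally, in part of this range the propagation is restored by a condition on the individual state at the scale $\sqrt\eps$.

\begin{theorem}\label{th:husimi}
Let $V\in W^{\sigma,p}(\R^d)$ with $\sigma\geq2$, $2\leq p<\infty$ and $\sigma p>d$. Suppose that $(\psi^\eps_0)$ has a Wigner probability measure $\mu_0$ and that the functions $\widetilde W^\eps(\psi^\eps_0)$ are uniformly integrable. Then $(\psi^\eps(t))$ has the Wigner measure $\Phi^t_*\mu_0$ for all $t$, where $\Phi^t$ is the DiPerna--Lions flow.
\end{theorem}

This applies to the potential of Theorem~\ref{th:counter}, with $\sigma=2$ and $p=d-1$. So the function $\omega(\eps)$ in that theorem cannot be replaced by a constant. We do not know whether Theorem~\ref{th:husimi} holds for all bounded $BV$ forces.

\medskip

{\bf Organization of the paper}: Section~\ref{sec:scheme} reduces Theorem~\ref{th:liouville} to a bound on the position density, which is obtained in Section~\ref{sec:morrey}. Section~\ref{sec:flow} contains the proof of Proposition~\ref{prop:flow}, and Section~\ref{sec:prop} that of Theorem~\ref{th:prop}. In Section~\ref{sec:guides} we build waveguides of small critical norm. They are used in Section~\ref{sec:counter} for Theorem~\ref{th:counter} and Corollary~\ref{cor}, and in Section~\ref{sec:generic} for Theorem~\ref{th:generic}. Section~\ref{sec:husimi} deals with Theorem~\ref{th:husimi}.

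\section{Scheme of the proof of Theorem~\ref{th:liouville}}\label{sec:scheme}

We denote by $\op(a)$ the semiclassical Weyl quantization, so that $\langle a,W^\eps(\psi)\rangle=(\op(a)\psi,\psi)$, and we use the symbolic calculus of~\cite{Zw}. We set $\En(x,\xi)=\frac12|\xi|^2+V(x)$.

Let $f=\sum_{k\geq0}f_k$ be the Littlewood--Paley decomposition, with partial sums $f_{\leq k}$. For $f\in W^{\sigma,p}$ and $q=\min(p,2)$, one has (see \cite{Tr})
\begin{equation}\label{eq:besov}
\|f_k\|_{L^p}=o(2^{-k\sigma}),\qquad \|f\|_{W^{\sigma,p}}\leq C\big\|(2^{k\sigma}\|f_k\|_{L^p})_k\big\|_{\ell^q}.
\end{equation}
We put $f^{[r]}(x)=\sup_{|y-x|\leq r}|f(y)|$. If $\widehat f$ is supported in $\{|\xi|\leq2^{k+1}\}$, then
\begin{equation}\label{eq:sup}
\|f^{[r]}\|_{L^p}\leq C(1+2^kr)^{d/p}\|f\|_{L^p}.
\end{equation}
Indeed $f=f*2^{kd}\varphi(2^k\cdot)$ for a fixed Schwartz function $\varphi$. Young's inequality gives the case $r=2^{-k}$, and a covering by balls of radius $2^{-k}$ gives the general case.

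For a nonnegative measure $\nu$ on $\R^d$, we set
$$[\nu]=\nu(\R^d)+\sup_{x\in\R^d,\,r>0}r^{-1}\nu(B(x,r)).$$
We use the following elementary form of the trace inequality (see \cite[Chapter 7]{AH}).

\begin{lemma}\label{lem:trace}
Let $V\in W^{\sigma,p}(\R^d)$ with $\lambda:=\sigma-\sigma_p>0$, and let $D_k=F_k^{[2^{-k}]}$. If $\nu$ is carried by a set $A$ and $\nu(B(x,r))\leq Mr$ for all balls, then
\begin{equation}\label{eq:trace1}
\int|F_k|^p\,d\nu\leq CM\,2^{k(d-1)}\int_{A+B(0,2^{-k})}D_k^p\,dx .
\end{equation}
Moreover, for every $\nu$ with $[\nu]<\infty$,
\begin{equation}\label{eq:trace2}
\int|F-F_{\leq k}|\,d\nu\leq C\,2^{-k\lambda}[\nu].
\end{equation}
\end{lemma}

\begin{proof}
Integrating $|F_k(x)|^p\leq C2^{kd}\int_{B(x,2^{-k})}D_k^p$ against $\nu$ gives~\eqref{eq:trace1}. By \eqref{eq:besov} and \eqref{eq:sup}, $\|D_k\|_{L^p}\leq C2^{-k(\sigma-1)}$, so H\"older's inequality yields $\int|F_k|\,d\nu\leq C2^{-k\lambda}[\nu]$. The measure $\nu$ vanishes on ${\mathcal H}^1$-null sets, and $F=\sum F_k$ at Lebesgue points. Summing over $k$ gives~\eqref{eq:trace2}.
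\end{proof}

The theorem is local in $U$. We fix $T>0$ and $(x_0,\xi_0)\in U$, and proceed in three steps.

\subsection{First step, localization in energy}
Set $c=|\xi_0|^2/8$ and $E_0=\En(x_0,\xi_0)$. Choose $\chi\in\Cc(\R,[0,1])$ supported in $\{|E-E_0|\leq c\}$ and equal to $1$ on $\{|E-E_0|\leq c/2\}$. Choose $\zeta\in\Cc(\Omega,[0,1])$ equal to $1$ on an open ball $B_0\ni x_0$ and supported in $\{V\leq V(x_0)+c\}$. Thus
\begin{equation}\label{eq:gap}
E-V(x)\geq2c\quad\hbox{for }E\in{\rm supp}\,\chi,\ x\in{\rm supp}\,\zeta .
\end{equation}
Let $U_0=\{x\in B_0,\ |\En-E_0|<c/4\}$.

\begin{lemma}\label{lem:energy}
For $a\in\Cc(U_0)$, the operator $\op(a)(1-\chi(H^\eps))$ tends to $0$ in norm.
\end{lemma}

\begin{proof}
Let $\|g^\eps\|\leq1$ and $v_n=(H^\eps-E_0)^{-n}(1-\chi(H^\eps))g^\eps$. Then $\|v_n\|\leq(2/c)^n$ and $v_n=(H^\eps-E_0)v_{n+1}$. After extraction, each $v_n$ has a Wigner measure $m_n$. For $\widetilde V\in\Cc(\R^d)$, the symbolic calculus gives
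$$\op(a)v_n=\op\big(a(\tfrac12|\xi|^2+\widetilde V-E_0)\big)v_{n+1}+O\big(\|\zeta(V-\widetilde V)\|_{L^\infty}\big)+o(1).$$
We take norms, let $\eps\to0$, and then let $\widetilde V\to V$ uniformly on ${\rm supp}\,\zeta$. This gives
$$\int|a|^2dm_n=\int|a|^2(\En-E_0)^2dm_{n+1}\leq(c/4)^2\int|a|^2dm_{n+1}.$$
Hence $\lim\|\op(a)v_0\|^2\leq C4^{-n}$ for all $n$.
\end{proof}

Set $u=\zeta\,\chi(H^\eps)\psi^\eps$. By the lemma,
\begin{equation}\label{eq:same}
\sup_t\|\op(a)(\psi^\eps(t)-u(t))\|\longrightarrow0\qquad\hbox{for }a\in\Cc(U_0).
\end{equation}
By interior elliptic estimates, $u$ is a smooth function of $t$ with values in $H^2$, and
\begin{equation}\label{eq:u}
i\eps\partial_tu=H^\eps u+\eps f,\qquad\sup_t\big(\|u\|+\|\eps\nabla u\|+\|f\|\big)\leq C.
\end{equation}
Here $f=(\nabla\zeta\cdot\eps\nabla+\frac\eps2\Delta\zeta)\chi(H^\eps)\psi^\eps$ vanishes on $B_0$. Equation~\eqref{eq:u} involves $V$ only on ${\rm supp}\,\zeta$. In this equation we multiply $V$ by a cut-off equal to $1$ near ${\rm supp}\,\zeta$, and so we assume $V\in W^{\sigma,p}(\R^d)$ until the end of Section~\ref{sec:morrey}.

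\subsection{Second step, the position density}
On average in time, $u$ is no more concentrated than the length measure of a curve.

\begin{proposition}\label{prop:morrey}
The measures $\nu^\eps=\big(\int_{-T}^T|u(t,x)|^2dt\big)dx$ satisfy $[\nu^\eps]\leq C$ for small $\eps$.
\end{proposition}

The proof is in Section~\ref{sec:morrey}.

\subsection{Third step, the rough part of the force}
Let $a\in\Cc(U_0)$ be real and let $Q=V-V_{\leq k}$. The kernel of $\op(a)$ is bounded by $\eps^{-d}\varrho((x-y)/\eps)$, with $\varrho$ even and rapidly decreasing. For each $w$ and almost every $x$,
$$|Q(x+\eps w)-Q(x)|\leq\eps|w|\int_0^1|\nabla Q(x+s\eps w)|\,ds.$$
We use $2|u(x)u(y)|\leq|u(x)|^2+|u(y)|^2$ and apply \eqref{eq:trace2} to the translates of $\nu^\eps$. We obtain
\begin{equation}\label{eq:rough}
\int_{-T}^T\frac1\eps\big|([Q,\op(a)]u,u)\big|\,dt\leq C\sup_{y}\int|\nabla Q(x+y)|\,d\nu^\eps(x)\leq C2^{-k\lambda}.
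\end{equation}

\subsection{Conclusion}
We differentiate $(\op(a)u,u)$ by means of~\eqref{eq:u}. The terms containing $f$ tend to $0$ because $f=0$ on $B_0$, and the symbolic calculus applies to $V_{\leq k}$. By \eqref{eq:same} and \eqref{eq:rough}, for fixed $k$ and uniformly in $t,t'\in[-T,T]$,
\begin{multline}\label{eq:approx}
\Big|\langle a,W^\eps(\psi^\eps(t))\rangle-\langle a,W^\eps(\psi^\eps(t'))\rangle\\
-\int_{t'}^t\langle\xi\cdot\nabla_xa+F_{\leq k}\cdot\nabla_\xi a,W^\eps(\psi^\eps(s))\rangle\,ds\Big|\leq C2^{-k\lambda}+o(1).
\end{multline}
The integral is at most $C_k|t-t'|$. Hence the functions $t\mapsto\langle a,W^\eps(\psi^\eps(t))\rangle$ are equicontinuous along any sequence $\eps\to0$. We cover $U$ by countably many sets $U_0$. Ascoli's theorem and a diagonal extraction then provide the subsequence and the continuous map $t\mapsto\mu_t$.

For $\beta\in\Cc(U_0,[0,1])$ and $g\in\Cc(\R^d)$, we have
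$$\int|g|^2\beta^2d\mu_t=\lim\|\op(\beta)gu(t)\|^2\leq\liminf\|gu(t)\|^2.$$
By Fatou's lemma and Proposition~\ref{prop:morrey}, the projection $\nu$ of $\int_{-T}^T{\bf 1}_{U_0}\mu_t\,dt$ on $\R^d_x$ satisfies $[\nu]<\infty$. So $F_{\leq k}\to F$ in $L^1(\nu)$ by~\eqref{eq:trace2}. Letting $\eps\to0$ and then $k\to\infty$ in \eqref{eq:approx} gives~\eqref{eq:L}.

\section{Proof of Proposition~\ref{prop:morrey}}\label{sec:morrey}

We use the multiplier method of Perthame and Vega~\cite{PV}, which was applied to Wigner measures in~\cite{BCKP}. The force term will be absorbed by means of Lemma~\ref{lem:trace}.

Let $\theta$ be a real Schwartz function with $\theta\geq1$ on $[-T,T]$ and $\widehat\theta$ compactly supported. The function $v=\theta(t)u$ solves
\begin{equation}\label{eq:v}
i\eps\partial_tv=H^\eps v+\eps g,\qquad g=\theta f+i\theta'u,
\end{equation}
and $v$, $\eps\nabla v$, $g$ are bounded in $L^2(\R^{1+d})$. It suffices to bound $[\nu]$ for $\nu=(\int_\R|v|^2dt)\,dx$. The Sobolev inequality in the single variable $x_1$ gives
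\begin{equation}\label{eq:small}
\frac1r\int_{B(y,r)}|v|^2dx\leq\frac{C}{r_0}\int_{B(y,2r_0)}\big(|v|^2+r_0^2|\nabla v|^2\big)dx,\qquad 0<r\leq r_0 .
\end{equation}
In particular, $[\nu]$ is finite for each $\eps$.

Fix $y\in\R^d$ and $r\geq\eps$, and set $\phi=(r^2+|x-y|^2)^{1/2}$ and $m=r^2\phi^{-3}$. Then
$$|\nabla\phi|\leq1,\qquad\nabla^2\phi\geq m\,{\rm Id},\qquad m+|\Delta\phi|\leq C/r,\qquad|\Delta^2\phi|+|\Delta m|\leq Cr^{-2}m,$$
and $m\geq1/(Cr)$ on $B(y,2r)$. We estimate
$$X=\iint m|v|^2\,dx\,dt,\qquad X'=\iint m|\eps\nabla v|^2\,dx\,dt.$$
Let $A=-i\eps(\nabla\phi\cdot\nabla+\frac12\Delta\phi)$, so that $Av$ is bounded in $L^2(\R^{1+d})$. Integrating $\frac d{dt}(Av,v)$ over $\R$, we find
$$\Big|\iint\Big(\nabla^2\phi(\eps\nabla v,\eps\nabla\overline v)-\frac{\eps^2}4\Delta^2\phi\,|v|^2+V\,{\rm div}(|v|^2\nabla\phi)\Big)\Big|\leq2\|g\|\,\|Av\|\leq C.$$
The term containing $V$ equals $\int F\cdot\nabla\phi\,d\nu$. Indeed this is true for $V_{\leq k}$, and one passes to the limit by uniform convergence on one side and by \eqref{eq:trace2} on the other. Therefore
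\begin{equation}\label{eq:virial}
X'\leq C+C(\eps/r)^2X+\int|F|\,d\nu .
\end{equation}
Next we multiply \eqref{eq:v} by $m\overline v$:
$${\rm Re}\iint m\overline v\,(i\eps\partial_t-V)v=\frac{X'}2-\frac{\eps^2}4\iint\Delta m\,|v|^2+\eps\,{\rm Re}\iint mg\overline v .$$
As a function of $t$, $v$ is a superposition of exponentials ${\rm e}^{-itE/\eps}$ with $E$ at distance $O(\eps)$ from ${\rm supp}\,\chi$. By Plancherel's theorem and \eqref{eq:gap}, the left side is at least $cX$ for small $\eps$. Hence
\begin{equation}\label{eq:ell}
cX\leq X'/2+C(\eps/r)^2X+C.
\end{equation}
If $r\geq L\eps$ with $L$ a large constant, \eqref{eq:virial} and \eqref{eq:ell} give $X+X'\leq C+C\int|F|\,d\nu$. This bounds $r^{-1}\nu(B(y,r))$ for $r\geq L\eps$, and also for $r\leq L\eps$ by \eqref{eq:small} with $r_0=L\eps$. With~\eqref{eq:trace2}, we arrive at
$$[\nu]\leq C+C\int|F|\,d\nu\leq C+C\|F_{\leq k}\|_{L^\infty}+C2^{-k\lambda}[\nu],$$
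where $C$ is independent of $k$ and $\eps$. It remains to fix $k$ so that $C2^{-k\lambda}\leq1/2$.

\section{The classical flow}\label{sec:flow}

\subsection{Preliminaries}\label{sec:DL}
Let $V\in W^{2,p}(\R^d)$ with $F\in L^d+L^\infty$. The last condition holds if $V$ is Lipschitz, or if $V\in W^{\sigma,p}$ with $\sigma p>d$. The field $b=(\xi,F(x))$ is divergence free, belongs to $W^{1,1}_{loc}$, and satisfies $|b|/(1+|z|)\in L^1+L^\infty$. By~\cite{DL}, there is a flow $\Phi^t$, unique up to null sets, which preserves Lebesgue measure and solves \eqref{eq:N} for almost every initial point. It is stable: if smooth potentials with bounded derivatives converge to $V$ in $W^{2,p}$, their flows at time $t$ converge to $\Phi^t$ locally in measure. When $V_{\leq k}\to V$ uniformly, it follows that $\En$ is constant along almost every trajectory of the flow.

\subsection{Uniqueness of the trajectories}\label{sec:unique}
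We first prove Proposition~\ref{prop:flow} for $V\in W^{\sigma,p}(\R^d)$ and $S=\emptyset$. Write $\Phi^t(z)=(\gamma(t),\dot\gamma(t))$.

Since $d\geq2$, the function $|F(x)|/|\xi|$ is locally integrable on $\R^{2d}$. The flow preserves the measure and its trajectories are locally bounded. So, for almost every $z$, $\dot\gamma\neq0$ almost everywhere and $|\ddot\gamma|/|\dot\gamma|\in L^1_{loc}(\R)$. By Gronwall's lemma, $\dot\gamma$ never vanishes.

For $r=2^{-j}$, define
$$G_j(x)=(\nabla F_{\leq j})^{[r]}(x)+\frac1r\sum_{k>j}(2^kr)^{\frac{d-1}p}\Big(r^{-d}\int_{B(x,3r)}D_k^p\Big)^{1/p}.$$
By \eqref{eq:sup}, and since $\sigma>\sigma_p$ and $\sigma\geq2$,
$$\|G_j\|_{L^p}\leq C\|\nabla F\|_{L^p}+\frac Cr\sum_{k>j}(2^kr)^{\frac{d-1}p}2^{-k(\sigma-1)}\leq C+Cr^{\sigma-2}\leq C.$$
We use the invariance of the measure again, together with Fatou's lemma. For almost every $z$, we get
\begin{equation}\label{eq:good}
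\liminf_{j\to\infty}\int_{-T}^TG_j(\gamma(t))\,dt<\infty\qquad\hbox{for all }T>0.
\end{equation}

Fix $z$ with these properties. Let $(y,\dot y)$ be any trajectory which agrees with $(\gamma,\dot\gamma)$ at some time, which we call $0$. We show that $y=\gamma$ on an interval $[0,\tau]$. The same argument works backwards in time, and uniqueness follows by connectedness.

Write $\dot\gamma(0)=ve$ with $|e|=1$ and $v>0$. For $\tau\leq1$ small, we have $\dot y\cdot e\geq v/2$, $\dot\gamma\cdot e\geq v/2$ and $|\dot\gamma|\leq2v$ on $[0,2\tau]$. Let $r=2^{-j}\leq2v\tau$ and $t\leq\tau$. We claim that
\begin{equation}\label{eq:claim}
\sup_{[0,t]}|y-\gamma|\leq r\quad\Longrightarrow\quad\int_0^t|F(y)-F(\gamma)|\,ds\leq Cr\int_0^{2\tau}G_j(\gamma)\,ds .
\end{equation}
The contribution of $F_{\leq j}$ is bounded by the mean value theorem. For the rest, cover $[0,t]$ by consecutive intervals $I\subset[0,2\tau]$ of length $r/(2v)$, and let $s\in I$. The image by $y$ of Lebesgue measure on $I\cap[0,t]$ is carried by $\overline B(\gamma(s),2r)$, and it satisfies the assumption of~\eqref{eq:trace1} with $M=4/v=8|I|/r$. For $k>j$, H\"older's inequality gives
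$$\int_{I\cap[0,t]}|F_k(y)|\leq C|I|\,(2^kr)^{\frac{d-1}p}\Big(r^{-d}\int_{B(\gamma(s),3r)}D_k^p\Big)^{1/p}.$$
The same bound holds with $\gamma$ in place of $y$. Both curves are bi-Lipschitz, so they are at Lebesgue points of $F$ at almost every time. We average over $s\in I$ and sum over $k$ and $I$, which proves~\eqref{eq:claim}.

By \eqref{eq:good}, there is a constant $\Lambda$, independent of $\tau$, such that the right side of \eqref{eq:claim} is at most $\Lambda r$ for infinitely many $j$. Take $\tau\leq1/(2\Lambda)$. For these $j$, the bound $|y-\gamma|\leq r$ on $[0,t]$ implies $|\dot y-\dot\gamma|\leq\Lambda r$, and therefore $|y-\gamma|\leq r/2$, on $[0,t]$. By continuity, $|y-\gamma|\leq r$ on the whole of $[0,\tau]$. Letting $j\to\infty$ gives $y=\gamma$.

\subsection{The singular set}
Now assume only \eqref{hyp}. Let $(K_n)$ be an exhaustion of $\Omega$ by compact sets, and let $\zeta_n\in\Cc(\Omega,[0,1])$ be equal to $1$ near $K_n$. Section~\ref{sec:unique} applies to the flow $\Phi^t_n$ of $\zeta_nV$. Fix $T>0$ and a compact set $K\subset\Omega\times\R^d$. The potentials $\zeta_nV$ have a common lower bound. By conservation of energy, $|\Phi_n^t(z)|\leq R$ for $|t|\leq T+1$ and almost every $z\in K$, with $R\geq1$ independent of $n$.

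Given $\delta\in(0,1)$, cover $S\cap\overline B(0,R)$ by finitely many open balls $B(x_i,r_i)$ with $\sum r_i^{d-1}<\delta$. A trajectory which enters $B(x_i,r_i)$ during $[-T,T]$ spends a time at least $r_i/R$ in $B(x_i,2r_i)\times\overline B(0,R)$. By invariance of the measure, the corresponding points of $K$ form a set of measure at most $Cr_i^{d-1}$. For large $n$, the trajectories which avoid all the balls stay above $K_n$. They are then trajectories of $V$ on $[-T,T]$, and they are unique because uniqueness is a local property. As $\delta$, $K$ and $T$ are arbitrary, Proposition~\ref{prop:flow} follows.

\section{Propagation of the measure}\label{sec:prop}

We rely on Ambrosio's superposition principle \cite[Theorem 3.2]{A08}. It concerns a weakly continuous family $(m_s)_{0\leq s\leq t}$ of probability measures on $\R^n$ solving $\partial_sm+{\rm div}(Bm)=0$, where $B$ is Borel and $\iint|B|\,dm_s\,ds<\infty$. It states that the $m_s$ are the marginals of a probability measure on the absolutely continuous integral curves of $B$. Since \eqref{eq:L} is only known on $U$, we first collapse the complement of a relatively compact subset of $U$ to a point.

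Fix $t$, say $t>0$, and a sequence which realizes a given Wigner measure of $(\psi^\eps(t))$. Extract from it the subsequence of Theorem~\ref{th:liouville}. Let $\beta\in\Cc(U)$ be nonnegative, let $O=\{\beta>0\}$, and set
$$\Psi(z)=(\beta(z),\beta(z)z)\in\R^{1+2d},\qquad m_s=\Psi_*({\bf 1}_O\mu_s)+(1-\mu_s(O))\,\delta_0 .$$
Both $\Psi$ and $d\Psi$ vanish outside $O$. On $O$, the map $\Psi$ has the smooth left inverse $(w_0,w)\mapsto w/w_0$. Define $B(\Psi(z))=d\Psi(z)\,b(z)$ for $z\in O$, where $b=(\xi,F)$, and $B=0$ elsewhere. For smooth $\varphi$,
$$\langle\varphi,m_s\rangle=\varphi(0)+\langle\varphi\circ\Psi-\varphi(0),\mu_s\rangle,\qquad\varphi\circ\Psi-\varphi(0)\in\Cc(U).$$
So Theorem~\ref{th:liouville} shows that the superposition principle applies to $(m_s)$ and $B$.

Almost every curve of the resulting measure lies in the compact set $\Psi(O)\cup\{0\}$ at rational times, hence at all times. As long as it avoids $0$, it is the image by $\Psi$ of a trajectory. Let $\G_O$ be the set of $z\in\G$ such that $\Phi^s(z)\in O$ for $0\leq s\leq t$. By Proposition~\ref{prop:flow}, a curve starting from $\Psi(z)$ with $z\in\G_O$ coincides with $\Psi(\Phi^s(z))$ until it reaches $0$. By continuity, it therefore does not reach $0$ during $[0,t]$. This proves $\mu_t\geq\Phi^t_*({\bf 1}_{\G_O}\mu_0)$.

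When $O$ increases to $U$, the set $\G_O$ increases to $\G$, and we obtain the inequality of Theorem~\ref{th:prop}. If $\mu_0(\G)=1$, it is an equality, because $\mu_t$ has mass at most one.

\section{Waveguides}\label{sec:guides}

For $q>1$, we measure potentials by
$$N_q(W)=\Big\|\Big(\sup_{1\leq p\leq\infty}2^{k\sigma_p}\|W_k\|_{L^p}\Big)_{k\geq0}\Big\|_{\ell^q}.$$
This norm is nonincreasing in $q$. It controls the $L^\infty$ norm, and by \eqref{eq:besov} it controls the $W^{\sigma_p,p}$ norm when $q\leq\min(p,2)$.

\subsection{Potentials concentrated near a curve}
Let $\Gamma:[0,L]\to\R^d$ be a smooth embedded arc, parametrized by its length $\tau$. Take an orthonormal normal frame $(e_i)$ which is parallel along $\Gamma$. Then $e_i'=-\kappa_i\Gamma'$, where $\kappa(\tau)\in\R^{d-1}$ is the curvature vector. Near $\Gamma$ we use the coordinates $x=\Gamma(\tau)+\sum y_ie_i(\tau)$, in which the metric is $(1-\kappa\cdot y)^2d\tau^2+dy^2$. For $w\in\Cc((0,L)\times\R^{d-1})$ and large $j$, set
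$$w^{(j)}(x)=2^{-j}w(\tau,2^jy).$$
We have $\|\nabla w^{(j)}\|_{L^\infty}\leq\|\nabla_yw\|_{L^\infty}+O(2^{-j})$.

\begin{lemma}\label{lem:scales}
For distinct large integers $j_1,\dots,j_M$ and any vectors $X_1,\dots,X_M$,
$$N_q\Big(\frac1M\sum_{i=1}^Mw^{(j_i)}(\cdot-X_i)\Big)\leq C(\Gamma,w)\,M^{\frac1q-1}.$$
\end{lemma}

\begin{proof}
The support of $w^{(j)}$ has measure $O(2^{-j(d-1)})$. Hence $\|\nabla^nw^{(j)}\|_{L^p}\leq C_n2^{j(n-\sigma_p)}$, uniformly in $p$. We use this with $n=0$ if $k\leq j$, and with $n=d+1$ if $k>j$. Since $1\leq\sigma_p\leq d$, we get $2^{k\sigma_p}\|(w^{(j)})_k\|_{L^p}\leq C2^{-|k-j|}$. The lemma follows from Young's inequality in $\ell^q$.
\end{proof}

From now on, $\chi\in\Cc(\R^{d-1})$ is a fixed function equal to $1$ on the unit ball.

\begin{lemma}\label{lem:steer}
Let $f\in\Cc((0,L),\R^{d-1})$, $q>1$ and $\eta>0$. There is $P\in\Cc(\R^d)$, supported within distance $\eta$ of $\Gamma({\rm supp}\,f)$, such that $P=-f(\tau)\cdot y$ near $\Gamma$ and
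$$N_q(P)\leq\eta,\qquad\|\nabla P\|_{L^\infty}\leq C_d\|f\|_{L^\infty}+\eta .$$
\end{lemma}

\begin{proof}
Take $w=-\chi(y)f(\tau)\cdot y$ and $P=\frac1M\sum_{j=M+1}^{2M}w^{(j)}$, with $M$ large.
\end{proof}

\subsection{Guiding an interval of energies}
With $f=2E\kappa$, the arc $\Gamma$ is a path of the potential $P$ for the single energy $E$. To guide nearby energies we add a weak confining well, and to cover an interval of energies we use many copies of $\Gamma$.

\begin{lemma}\label{lem:guide}
Let $c:\R\to\R^{d-1}$ be smooth, with $c''$ compactly supported in $(a,b)$, and let $\Gamma$ be the graph $x'=c(x_1)$ over $[a,b]$. Let $J\subset(0,\infty)$ be a compact interval, $q>1$ and $\eta>0$. There is $W\in\Cc(\{a<x_1<b\})$, supported within distance $\eta$ of $\Gamma$, with
$$N_q(W)\leq\eta,\qquad\|\nabla W\|_{L^\infty}\leq C_d\|c''\|_{L^\infty}\max J+\eta,$$
and with the following property. For each $E\in J$, some trajectory of $W$ of energy $E$ runs with $\dot x_1>0$ along a graph $x'=\widetilde c(x_1)$ such that $\|\widetilde c-c\|_{{\mathcal C}^1([a,b])}\leq\eta$.
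\end{lemma}

\begin{proof}
Choose $0<\tau_1<\tau_2<L$ with ${\rm supp}\,\kappa\subset(\tau_1,\tau_2)$. Choose $\beta\in\Cc((0,L))$ equal to $1$ on $[\tau_1,\tau_2]$, and set $w=\beta(\tau)\chi(y)|y|^2$. Let $A$ be a constant, depending only on $\Gamma$ and $J$, which will be fixed below, and let $M$ be large. Take $E_1,\dots,E_M\in J$ such that each $E\in J$ is within $|J|/M$ of one of them. Take distinct vectors $X_i$ orthogonal to the $x_1$ axis, with $|X_i|<\eta/2$. Since $\Gamma$ is a graph, the arcs $\Gamma+X_i$ have disjoint neighborhoods, which we fix. We define
$$W=\sum_{i=1}^M\Big(P_i+\frac AM\,w^{(j_i)}\Big)(\cdot-X_i).$$
Here $P_i$ is given by Lemma~\ref{lem:steer} for $f=2E_i\kappa$. We take it with $N_q(P_i)\leq\eta/(2M)$, and with support in $\{\tau_1<\tau<\tau_2\}$ and, after translation, in the neighborhood of the $i$-th arc. The integers $j_i$ are distinct, large, and chosen last. By Lemmas~\ref{lem:scales} and~\ref{lem:steer}, the bounds on $W$ hold when $M$ is large.

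Let $|E-E_i|\leq|J|/M$. We translate so that $X_i=0$, and we set $\rho=2^{-j_i}$. We may assume that $\rho\leq1/M$ and that $P_i=-2E_i\kappa\cdot y$ for $|y|\leq\rho$. Consider the trajectory of energy $E$ which starts from $\Gamma(0)$ in the direction of $\Gamma$. It remains on $\Gamma$ until $\tau=\tau_1$, because this part of $\Gamma$ is straight and the force vanishes on it.

In the region $\tau_1\leq\tau\leq\tau_2$, $|y|\leq\rho$, let $\varpi$ be the momentum conjugate to $\tau$. The energy is
\begin{equation}\label{eq:ham}
E=\frac{\varpi^2}{2(1-\kappa\cdot y)^2}+\frac{|\dot y|^2}2-2E_i\,\kappa\cdot y+\frac{A|y|^2}{M\rho}.
\end{equation}
The constants in the next estimates depend only on $\Gamma$ and $J$, and not on $A$ or $M$. By~\eqref{eq:ham}, $\varpi=O(1)$. As long as $\varpi>0$, Hamilton's equations give
$$\frac d{d\tau}\frac{\varpi^2}2=(1-\kappa\cdot y)^2\Big(2E_i-\frac{\varpi^2}{(1-\kappa\cdot y)^3}\Big)\kappa'\cdot y,\qquad\frac{\varpi^2}2\Big|_{\tau=\tau_1}=E.$$
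A first integration gives $\varpi^2/2=E+O(\rho)$, so that $\varpi$ stays away from zero. The large bracket is then $O(1/M)$, and a second integration gives $\varpi^2/2=E+O(\rho/M)$. Returning to~\eqref{eq:ham}, we get
$$\frac{|\dot y|^2}2+\frac{A|y|^2}{M\rho}=E-\frac{\varpi^2}2+(2E_i-\varpi^2)\,\kappa\cdot y+O(\rho^2)\leq C_0\frac\rho M .$$
We fix $A=4C_0$. Then $|y|\leq\rho/2$, so the trajectory cannot leave the region through $|y|=\rho$. It reaches $\tau=\tau_2$, with $\dot y=O(\sqrt\rho)$ all along.

For $\tau\geq\tau_2$, the coordinates $(\tau,y)$ are Cartesian. In the fixed neighborhood of $\Gamma$, we have $W=O(\rho)$ and $\partial_\tau W=O(\rho)$ there. Thus $\dot\tau=\sqrt{2E}+O(\rho)$ for bounded times, and $|y|+|\dot y|=O(\sqrt\rho)$ by conservation of energy. If $\rho$ is small enough, the trajectory stays in that neighborhood until it leaves the slab, and it is as close to $\Gamma$ as required.
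\end{proof}

\section{Focusing of the measure}\label{sec:counter}

We prove Theorem~\ref{th:counter}. We identify a line $x'=\ell^0+\ell^1x_1$ with the corresponding affine function and with $\ell=(\ell^0,\ell^1)\in\R^{2d-2}$. On $\{x_1<0,\ \xi_1>0\}$ we use the coordinates $(x_1,\ell,E)$, where $\ell$ is the line through $x$ with direction $\xi$ and $E=|\xi|^2/2$. Choose $r_0>0$, an open interval $I\Subset(-\infty,0)$ and a compact interval $J\subset(0,\infty)$ such that $|\ell|\leq r_0/2$ on $K$ and
$$K\subset K':=\{x_1\in I,\ |\ell|<2r_0,\ E\in{\rm int}\,J\}.$$

\subsection{Construction of the potential}
We construct by induction smooth functions $W^n$, compactly supported in the slabs $\Sigma_n=\{2^{-n-1}<x_1<2^{-n}\}$, with $|W^n|\leq\frac12\min J$. We set $V^n=\sum_{m<n}W^m$ and $r_n=8^{-n}r_0$. All the graphs below will have slopes bounded by a constant which depends only on $r_0$. A trajectory which follows such a graph with energy in $J$ satisfies $\dot x_1>c_0$, where $c_0>0$ depends only on $K$.

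Fix $\delta'\in(0,1)$. Let ${\mathcal O}_n$ be the set of pairs $(\ell,E)$ such that the trajectory of $V^n$ which comes from $x_1=-\infty$ along $\ell$ with energy $E$ satisfies $\dot x_1>c_0$ at all times, and leaves along a line $\ell^+$ with $|\ell^+|<\delta'$. This set is open. The induction hypothesis is:
\begin{equation}\label{eq:ind}
\hbox{if }|\ell|\leq r_0/2\hbox{ and }E\in J,\hbox{ there is }\ell'\hbox{ with }|\ell'-\ell|<r_n\hbox{ and }(\ell',E)\in{\mathcal O}_n .
\end{equation}
For $n=0$, it holds with $\ell'=0$.

Assume \eqref{eq:ind} for some $n$, and take a finite $\frac12r_{n+1}$-net of $\{|\ell|\leq r_0/2\}$. For each line $\ell$ of the net, by compactness, $J$ is covered by finitely many compact intervals $J_\alpha\subset J$ for which there are lines $\ell'_\alpha$ with
$$|\ell'_\alpha-\ell|<r_n,\qquad\{\ell'_\alpha\}\times J_\alpha\subset{\mathcal O}_n.$$
We collect all these triples in a finite list $(\ell_\alpha,\ell'_\alpha,J_\alpha)$. Let $\vartheta$ be a fixed smooth function equal to $0$ on $(-\infty,0.6]$ and to $1$ on $[0.9,\infty)$, and set
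$$c_\alpha(x_1)=\ell_\alpha(x_1)+\vartheta(2^nx_1)\,(\ell'_\alpha-\ell_\alpha)(x_1)+y_\alpha .$$
Then $|c_\alpha'|\leq Cr_0$ and $|c_\alpha''|\leq C4^nr_n=Cr_02^{-n}$. The vectors $y_\alpha\in\R^{d-1}$ can be chosen arbitrarily small and such that the graphs of the $c_\alpha$ are pairwise disjoint. Indeed, it suffices that each $y_\alpha-y_{\alpha'}$ avoid a smooth curve of $\R^{d-1}$, and $d\geq3$.

We apply Lemma~\ref{lem:guide} to each pair $(c_\alpha,J_\alpha)$ in $\Sigma_n$, with $q=q_n=1+\frac1{n+1}$, and we let $W^n$ be the sum of the resulting potentials. For small $\eta$, their supports are disjoint, and each guided trajectory meets only its own potential. It enters $\Sigma_n$ along a line at distance $O(\eta+|y_\alpha|)$ from $\ell_\alpha$, and leaves along a line at distance $O(\eta+|y_\alpha|)$ from $\ell'_\alpha$. Since ${\mathcal O}_n$ is a neighborhood of the compact set $\{\ell'_\alpha\}\times J_\alpha$, property \eqref{eq:ind} holds for $n+1$ if the $y_\alpha$ and then $\eta$ are small enough. We can also ensure $|W^n|\leq\frac12\min J$ and
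\begin{equation}\label{eq:Wn}
\|W^n\|_{{\mathcal C}^1}\leq C2^{-n},\qquad N_{q_n}(W^n)\leq2^{-n}.
\end{equation}

We impose one more condition on $\eta$. Let $A_n$ be the open set of points of $K'$ with $(\ell,E)\in{\mathcal O}_n$. By \eqref{eq:ind}, there is a constant $C_1$, independent of $n$, such that
$$a_n:=\min_{z\in K}|A_n\cap B(z,C_1r_n)|>0.$$
The number $a_n$ does not depend on $W^n$. Let $Z_n$ be the set of points of $K'$ whose line meets ${\rm supp}\,W^n$. The lines which meet a smooth arc depend on $d$ parameters, and $d<2d-2$, so they form a null set. Hence $|Z_n|\to0$ as $\eta\to0$, and we require
\begin{equation}\label{eq:Zn}
|Z_n|\leq2^{-n-2}\min(\delta,a_0,\dots,a_n).
\end{equation}

Set $V=\sum_nW^n$. By \eqref{eq:Wn}, the series converges in ${\mathcal C}^1$ and for every norm $N_q$ with $q>1$. Thus $V$ has the announced regularity and support.

\subsection{The flow}
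The flows of $V^n$ converge to $\Phi^t$ by Section~\ref{sec:DL}. On $K\setminus\bigcup_nZ_n$ they all coincide with the free motion, which proves (i). Now let
$$A=\bigcup_{n}\Big(A_n\setminus\bigcup_{m\geq n}Z_m\Big).$$
By \eqref{eq:Zn}, every ball centered at a point of $K$ meets $A$ in a set of positive measure. If $z\in A_n\setminus\bigcup_{m\geq n}Z_m$, its trajectory for $V^m$ is the same for all $m\geq n$, and it is a trajectory of $V$. Choose $T$ with $c_0T\geq1-\inf I$. At time $T$, this trajectory is on its outgoing line, and it satisfies $|z|\leq R$ and $|x'|+|\xi'|\leq C\delta'$, where $R$ and $C$ depend only on $K$. We take $\delta'\leq\delta/C$. Then
\begin{equation}\label{eq:target}
\Phi^T(z)\in{\mathcal T}_\delta\quad\hbox{for almost every }z\in A.
\end{equation}

\subsection{The initial data}
Let $h=\sqrt\eps$. For $z=(x_0,\xi_0)$, define the wave packet
$$\WP_zg(x)=h^{-d/2}g\Big(\frac{x-x_0}h\Big){\rm e}^{i\xi_0\cdot(x-x_0)/\eps}.$$
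With $g_0(y)=\pi^{-d/4}{\rm e}^{-|y|^2/2}$, one has $\widetilde W^\eps(\psi)(z)=(2\pi\eps)^{-d}|(\psi,\WP_zg_0)|^2$. Let $|g|_*=\max_{|\alpha|\leq N}\sup_y\langle y\rangle^N|\partial^\alpha g(y)|$, with $N=N(d)$ large. Integration by parts gives
\begin{equation}\label{eq:overlap}
|(\WP_zg,\WP_{z'}g')|\leq C\,|g|_*|g'|_*\,\langle(z-z')/h\rangle^{-2d-1}.
\end{equation}

We shall use the main theorem of \cite{FLP} in the following form. Let $V$ be bounded and Lipschitz with $\nabla V\in BV_{loc}$. Let $\varrho^\eps$ be density matrices such that $\varrho^\eps\leq C\eps^d$, ${\rm tr}(H^\eps\varrho^\eps H^\eps)\leq C$, and whose Wigner measure is a probability density $f$. Then their evolution at time $t$ has the Wigner measure $\Phi^t_*f$.

\begin{lemma}\label{lem:pure}
Let $f$ be a bounded, compactly supported probability density. There is a family $(\psi_0^\eps)$, with Wigner measure $f$ and $\widetilde W^\eps(\psi^\eps_0)\leq C\|f\|_{L^\infty}$, such that $(\psi^\eps(T))$ has the Wigner measure $\Phi^T_*f$.
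\end{lemma}

\begin{proof}
Take $g\in\Cc((-2\pi,2\pi)^d)$ with $\sum_{n\in\Z^d}|g(y+2\pi n)|^2=(2\pi)^{-d}$. The functions $e_z=\WP_zg$, for $z$ in the lattice $4\pi h\Z^d\times h\Z^d$, are orthonormal. Let $c_z^2$ be the integral of $f$ over the lattice cell of $z$, so that $c_z^2\leq C\|f\|_{L^\infty}\eps^d$. The theorem just quoted applies to $\varrho^\eps=\sum c_z^2(\cdot,e_z)e_z$.

Set $\psi^\eps_0=\sum s_zc_ze_z$, with independent random signs $s_z$. For all choices of signs, $\|\psi_0^\eps\|=1$, and \eqref{eq:overlap} gives the bound on the Husimi function. For any bounded operator $B$,
$${\mathbb E}\,\big|(B\psi_0^\eps,\psi_0^\eps)-{\rm tr}(B\varrho^\eps)\big|^2\leq2\sum_{z,z'}c_z^2c_{z'}^2|(Be_z,e_{z'})|^2\leq C\|f\|_{L^\infty}\eps^d\|B\|^2 .$$
We apply this to $B={\rm e}^{itH^\eps/\eps}\op(a_l){\rm e}^{-itH^\eps/\eps}$, for $t\in\{0,T\}$ and a dense sequence $(a_l)$ of test functions. It follows that the signs can be chosen, for each $\eps$, so that all these differences tend to zero.
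\end{proof}

Given $\mu_0$, set
$$f_n=\int_K\frac{{\bf 1}_{A\cap B(z,1/n)}}{|A\cap B(z,1/n)|}\,d\mu_0(z).$$
The denominator is continuous and positive on $K$. So $f_n$ is a bounded probability density carried by $A$, and $f_n\to\mu_0$ weakly. By \eqref{eq:target}, a subsequence of $\Phi^T_*f_n$ converges to a probability on ${\mathcal T}_\delta$. We apply Lemma~\ref{lem:pure} to each $f_n$, and let $n=n(\eps)$ tend to infinity along this subsequence. If it does so slowly enough, the resulting family satisfies (ii). Theorem~\ref{th:counter} is proved.

\subsection{Proof of Corollary~\ref{cor}}
Proposition~\ref{prop:flow} and Theorem~\ref{th:prop} show that (a) implies (b) and (c). If $2\leq\sigma\leq\sigma_p$, then $d\geq3$, and we apply Theorem~\ref{th:counter} to a ball $K$. Let $\mu_0$ be a smooth probability density on $K$. Since $\Phi^T$ preserves Lebesgue measure and $|{\mathcal T}_\delta|\to0$, we have $\Phi^T_*\mu_0({\mathcal T}_\delta)<1$ for small $\delta$. So (b) fails.

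Every $z\in K$ is a limit of points of $A$, and $F$ is continuous. By Ascoli's theorem, some trajectory issued from $z$ is in ${\mathcal T}_\delta$ at time $T$. It differs from $\Phi^t(z)$ unless $z$ belongs to a set of measure $|{\mathcal T}_\delta|$. So (c) fails as well.

\section{Generic potentials}\label{sec:generic}

We prove Theorem~\ref{th:generic}. We equip the probability measures on $\R^{2d}$ with the bounded Lipschitz distance. Let ${\mathcal Z}$ be the space of continuous paths from $[0,T]$ to this space, with the uniform distance. It is separable.

A \emph{pattern} is a finite family of disjoint, smooth, embedded, oriented arcs $\Gamma_i$. Each has a marked interior point, an energy $E_i$ and a weight $c_i>0$, with $\sum c_i=1$. Suppose that $V<E_i$ on $\Gamma_i$, and let $\gamma_i(t)$ move along $\Gamma_i$ from the marked point with speed $\sqrt{2(E_i-V)}$. The pattern is \emph{admissible} for $V$ if, in addition, no $\gamma_i$ reaches the end of its arc during $[0,T]$. Its \emph{path} is then $\sum c_i\delta_{(\gamma_i(t),\dot\gamma_i(t))}\in{\mathcal Z}$. The travel time is $\int|d\Gamma_i|/\sqrt{2(E_i-V)}$. Hence admissibility is an open condition, and $\gamma_i\in{\mathcal C}^1$ depends continuously on $(\Gamma_i,V)\in{\mathcal C}^1\times Y$.

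For any $V\in Y$, each path $\int\delta_{(\gamma(t),\dot\gamma(t))}d\Pi$ of the theorem is a limit of paths of admissible patterns. To see this, approximate $\Pi$ by a finitely supported measure and extend its curves slightly at both ends. Since $d\geq3$, these immersed curves are ${\mathcal C}^1$ limits of disjoint smooth embedded arcs.

Let ${\mathcal B}$ run over a countable base of open sets of ${\mathcal Z}$. Let $Y_{\mathcal B}$ be the set of $V\in Y$ which have an admissible pattern with path in ${\mathcal B}$. Let $Y_{{\mathcal B},n}$ be the set of $V\in Y$ such that $t\mapsto\widetilde W^\eps(\psi^\eps(t))$ belongs to ${\mathcal B}$ for some $\eps<1/n$ and some datum. Both sets are open, the second one by Duhamel's formula. We claim that
\begin{equation}\label{eq:dense}
Y_{\mathcal B}\subset\overline{Y_{{\mathcal B},n}} .
\end{equation}
It suffices to approximate a potential $V\in Y_{\mathcal B}\cap\Cc$. The curves $\gamma_i$ are then smooth, and $f_i=\ddot\gamma_i+\nabla V(\gamma_i)$ is normal to $\Gamma_i$ by conservation of energy. We cut $f_i$ off near the ends of $\Gamma_i$, without changing it on $\gamma_i([0,T])$. Lemma~\ref{lem:steer} gives potentials $P_i$, with disjoint supports and arbitrarily small norms in $Y$, such that each $\gamma_i$ solves Newton's equation for $V+\sum P_i$ on $[0,T]$. This potential is smooth. We take as datum the normalization of $\sum\sqrt{c_i}\,\WP_{(\gamma_i(0),\dot\gamma_i(0))}g_0$. By Egorov's theorem, its Husimi path converges in ${\mathcal Z}$ to the path of the pattern as $\eps\to0$. Thus $V+\sum P_i\in Y_{{\mathcal B},n}$, which proves~\eqref{eq:dense}.

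The boundaries of the open sets $Y_{{\mathcal B},n}$ are closed and nowhere dense. Let $V$ lie outside all of them, and let $\Pi$ be given. If ${\mathcal B}$ contains the path of $\Pi$, then $V\in Y_{\mathcal B}$. By \eqref{eq:dense}, $V\in Y_{{\mathcal B},n}$ for every $n$. Letting ${\mathcal B}$ shrink to that path and $n\to\infty$ completes the proof.

\section{Data with uniformly integrable Husimi functions}\label{sec:husimi}

We prove Theorem~\ref{th:husimi} at a time $T>0$; negative times are similar. We use a superposition of Hagedorn's Gaussian packets~\cite{Ha}, as is done for smooth potentials in~\cite{LL}, but we discard a small set of centers.

\subsection{Choice of the centers}
Choose $j$ with $2^{-j}\leq h<2^{1-j}$. Set $V^h=V_{\leq j}$, $w=(V-V^h)/\eps$, and
$$G(x)=\sup_y\Big\langle\frac{y-x}h\Big\rangle^{-d-1}\Big(|w(y)|+\sum_{3\leq|\alpha|\leq N}h^{|\alpha|-2}|\partial^\alpha V^h(y)|\Big).$$
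By \eqref{eq:besov} and \eqref{eq:sup}, and since $\sigma p>d$ and $\sigma\geq2$, we have for $|\alpha|\geq3$
\begin{align*}
\|w^{[h]}\|_{L^p}&\leq Ch^{-2}\sum_{k>j}2^{(k-j)d/p}\|V_k\|_{L^p}\longrightarrow0,\\
h^{|\alpha|-2}\|(\partial^\alpha V^h)^{[h]}\|_{L^p}&\leq C\sum_{k\leq j}2^{(k-j)(|\alpha|-2)}\,2^{2k}\|V_k\|_{L^p}\longrightarrow0 .
\end{align*}
The function $G$ is bounded by a summable combination of translates of these functions. Therefore $\|G\|_{L^p}\to0$ as $\eps\to0$.

Let $z_t=(x_t,\xi_t)=\Phi_h^t(z)$ be the flow of $V^h$. Given $R$ and $\Lambda$, let $A_\eps$ be the set of $z\in B(0,R)$ such that
$$\int_0^T|\nabla^2V^h(x_t)|\,dt\leq\Lambda,\qquad\int_0^TG(x_t)^2\,dt\leq\|G\|_{L^p}.$$
The flow preserves the measure, and it keeps $B(0,R)$ in a fixed ball during $[0,T]$ because $V^h$ is uniformly bounded. Since $p\geq2$, Chebyshev's inequality gives
\begin{equation}\label{eq:Aeps}
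|B(0,R)\setminus A_\eps|\leq C_R/\Lambda+o(1).
\end{equation}

\subsection{The approximate propagator}
For $z\in A_\eps$, let $g_z(t)$ solve
$$i\partial_tg_z=-\tfrac12\Delta_yg_z+\tfrac12\,\nabla^2V^h(x_t)(y,y)\,g_z,\qquad g_z(0)=g_0 .$$
By Gronwall's lemma, applied to the $L^2$ norms of the functions $y^\alpha\partial^\beta g_z$, all Schwartz seminorms of $g_z(t)$ are bounded in terms of $\Lambda$ and $T$. Let $S_z(t)=\int_0^t(\frac12|\xi_s|^2-V^h(x_s))\,ds$. For $c\in L^2(\R^{2d})$, set
$$\phi_z(t)={\rm e}^{iS_z(t)/\eps}\,\WP_{z_t}g_z(t),\qquad I_tc=(2\pi\eps)^{-d/2}\int_{A_\eps}c(z)\phi_z(t)\,dz .$$
A direct computation gives
$$\eps^{-1}(H^\eps-i\eps\partial_t)\phi_z={\rm e}^{iS_z/\eps}\,\WP_{z_t}(r_zg_z)+w\,\phi_z .$$
Here $\eps r_z(y)$ is the difference between $V^h(x_t+hy)$ and its Taylor polynomial of order two at $y=0$. By the definition of $G$, $|\partial^\alpha r_z(y)|\leq CG(x_t)\langle y\rangle^{d+4}$ for $|\alpha|\leq N$. Hence $|r_zg_z|_*\leq CG(x_t)$.

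Since $z\mapsto z_t$ preserves the measure, \eqref{eq:overlap} and Schur's lemma give, for any family of profiles $f_z$,
\begin{equation}\label{eq:bessel}
\Big\|\eps^{-d/2}\int\WP_{z_t}f_z\,dz\Big\|^2\leq C\int|f_z|_*^2\,dz .
\end{equation}
This controls the terms containing $r_z$. For the term containing $w$, take a partition $\sum_{n\in\Z^d}\theta_n^2=1$, with $\theta_n(x)=\theta(x/h-n)$ and $\theta\in\Cc$. On ${\rm supp}\,\theta_n$ we have $|w|\leq CG(x_t)\langle n-x_t/h\rangle^{d+1}$, for every $z$. The profile of $\theta_n\phi_z$ has a norm $|\cdot|_*$ bounded by $C\langle n-x_t/h\rangle^{-2d-2}$. Applying \eqref{eq:bessel} for each $n$, we get
$$\|wI_tc\|^2\leq\sum_n\Big(\sup_{{\rm supp}\,\theta_n}|w|^2\Big)\|\theta_nI_tc\|^2\leq C\int_{A_\eps}|c(z)|^2G(x_t)^2\,dz .$$
Duhamel's formula, the Cauchy--Schwarz inequality in $t$ and the definition of $A_\eps$ now yield, in operator norm,
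\begin{equation}\label{eq:duhamel}
\|{\rm e}^{-iTH^\eps/\eps}I_0-I_T\|\leq C\|G\|_{L^p}^{1/2}\longrightarrow0 .
\end{equation}
For $a\in\Cc(\R^{2d})$, the function $(\op(a)-a(z_T))\phi_z(T)$ is a packet centered at $z_T$ whose profile is $O(h)$ for $|\cdot|_*$. By \eqref{eq:bessel},
\begin{equation}\label{eq:intertwine}
\|\op(a)I_Tc-I_T((a\circ\Phi_h^T)\,c)\|\leq Ch\|c\| .
\end{equation}

\subsection{End of the proof of Theorem~\ref{th:husimi}}
Take $c(z)=(2\pi\eps)^{-d/2}(\psi_0^\eps,\WP_zg_0)$, so that $|c|^2=\widetilde W^\eps(\psi_0^\eps)$. The map $\psi_0^\eps\mapsto c$ is an isometry, and $I_0c$ is the image of ${\bf 1}_{A_\eps}c$ by its adjoint. Let $\eta>0$. Since $\mu_0$ is a probability and $|c|^2$ is uniformly integrable, \eqref{eq:Aeps} allows us to choose $R$ and then $\Lambda$ so that, for small $\eps$,
$$\|\psi_0^\eps-I_0c\|\leq\|(1-{\bf 1}_{A_\eps})\,c\|\leq\eta .$$
By \eqref{eq:duhamel} and \eqref{eq:intertwine},
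\begin{align*}
(\op(a)\psi^\eps(T),\psi^\eps(T))&=\big(I_0((a\circ\Phi^T_h)\,c),\psi^\eps_0\big)+O(\eta)+o(1)\\
&=\int a\circ\Phi_h^T\ \widetilde W^\eps(\psi_0^\eps)\,dz+O(\eta)+o(1),
\end{align*}
where the constant in $O(\eta)$ depends only on $a$. The functions $a\circ\Phi_h^T$ are uniformly bounded and converge to $a\circ\Phi^T$ locally in measure. By the Dunford--Pettis theorem, $\widetilde W^\eps(\psi^\eps_0)$ converges to $\mu_0$ weakly in $L^1$. So the last integral tends to $\int a\circ\Phi^T\,d\mu_0$. As $\eta$ is arbitrary, the theorem follows.

\end{document}
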